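\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tB}{\widetilde{\cB}}
\newcommand{\tM}{\widetilde{\cM}}
\newcommand{\tQ}{\widetilde{\cQ}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
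\newcommand{\sC}{\mathsf{C}}
\newcommand{\qN}{\mathsf{qN}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\lm}{\triangleright}
\newcommand{\rmu}{\triangleleft}

\title[Quasi-normalizers in free quantum groups]{Convergence algebras and quasi-normalizers in free quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cM$ be the von Neumann algebra of a free orthogonal or free unitary quantum group with arbitrary parameter matrix, or of a hyperbolic group. We show that the quasi-normalizer of every diffuse amenable subalgebra of $\cM$ with expectation generates an amenable algebra. This strengthens strong solidity. We also prove the Peterson--Thom property for chains of abelian subalgebras and, for II$_1$ factors, up to bounded multiplicity. In particular an irreducible hyperfinite subfactor lies in at most three maximal amenable subalgebras. The proofs rest on a Cotlar identity which forces invariant states on a boundary algebra to be atomic.
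\end{abstract}

\maketitle

\section{Introduction}

A von Neumann algebra is strongly solid if the normalizer of each diffuse amenable subalgebra with expectation generates an amenable algebra. Ozawa and Popa \cite{OP} established this for free group factors, and Chifan and Sinclair \cite{CS} for hyperbolic groups. Free quantum groups with $F=\mathrm{id}_N$ were treated in \cite{Isono15,FV}. Caspers \cite{Caspers} then proved that $L_\infty(O_N^+(F))$ and $L_\infty(U_N^+(F))$ are strongly solid for every $F$, using the work of Boutonnet, Houdayer and Vaes \cite{BHV} in type III. The class of examples has since grown considerably \cite{CaspersRiesz,DP,Isono26}. These results rely on weak compactness, and they control the normalizer or the stable normalizer.

A stronger rigidity statement is the \emph{Peterson--Thom property} \cite{PT}: two amenable subalgebras with diffuse intersection generate an amenable algebra. Its status is as follows.
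\begin{enumerate}
\item It holds for free group factors, by Hayes' approach through $1$-bounded entropy \cite{Hayes} and the strong convergence theorems of \cite{BC,BoC}. Amenability of quasi-normalizers is among the consequences \cite{HJK}. Related results for free Araki--Woods factors are in \cite{HJKN}.
\item That approach needs random matrix models with strong concentration. It is not available for $L_\infty(O_N^+)$, which is strongly $1$-bounded \cite{BV}.
\item For hyperbolic groups the property is conjectured in \cite[Conjecture 5.7]{ACFI}. It is proved there when one of the two algebras comes from a subgroup.
\end{enumerate}

In this paper we go beyond strong solidity by a boundary argument that uses neither weak compactness nor random matrices.

\begin{dfn}[\cite{Popa}]
The \textbf{quasi-normalizer} $\qN_\cM(\cQ)$ of a von Neumann subalgebra $\cQ\subseteq\cM$ is the set of $x\in\cM$ for which there are $x_1,\dots,x_m\in\cM$ with $\cQ x\subseteq\sum_i x_i\cQ$ and $x\cQ\subseteq\sum_i\cQ x_i$. It is a $*$-algebra containing the normalizer of $\cQ$.
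\end{dfn}

\begin{thmA}
Let $\cM$ be $L_\infty(O_N^+(F))$ or $L_\infty(U_N^+(F))$, with $N\geq2$ and $F\in GL_N(\bC)$, or let $\cM=L(\Gamma)$ for a hyperbolic group $\Gamma$.
\begin{enumerate}
\item If $\cQ\subseteq\cM$ is diffuse, amenable and with expectation, then $\qN_\cM(\cQ)''$ is amenable.
\item To each diffuse abelian $\cD\subseteq\cM$ with expectation one can assign an amenable $\cE(\cD)\subseteq\cM$ with expectation, with the following properties. It contains $\qN_\cM(\cD)$ and every unitary $u$ for which $u\cD u^*\cap\cD$ is diffuse. Moreover, $\cE(\cD_1)=\cE(\cD_2)$ whenever $\cD_1$ and $\cD_2$ commute or have diffuse intersection.
\end{enumerate}
\end{thmA}

By (1), a non-amenable $\cM$ as above has no quasi-regular diffuse amenable subalgebra with expectation. For instance, it is not the crossed product of a diffuse amenable algebra by a discrete quantum group. By (2), abelian subalgebras that are connected by chains with diffuse intersections, or by sequential commutation \cite{KP}, all lie in one amenable algebra. In the II$_1$ case we can also control arbitrary amenable extensions.

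\begin{thmB}
Let $\cM$ be $L_\infty(O_N^+)$ or $L_\infty(U_N^+)$ with $N\geq3$, or $L(\Gamma)$ for an icc hyperbolic group $\Gamma$. Let $\cQ\subseteq\cM$ be diffuse and amenable.
\begin{enumerate}
\item There is a single amenable subalgebra $\cR$ of a corner of $M_5(\cM)$ into which every amenable $\cP$ with $\cQ\subseteq\cP\subseteq\cM$ can be conjugated. That is, there are $v\in M_{1,5}(\cM)$ with $vv^*=1$ and a normal $*$-homomorphism $\theta:\cP\to\cR$ such that $av=v\theta(a)$ for all $a\in\cP$.
\item If $\cQ'\cap\cM=\bC$, then $\cQ$ is contained in at most three maximal amenable subalgebras of $\cM$.
\end{enumerate}
\end{thmB}

To our knowledge both theorems are new for $L_\infty(O_N^+)$ and for general hyperbolic groups. The full Peterson--Thom property would replace `three' by `one', for every diffuse amenable $\cQ$. \emph{We do not prove this.} Remark \ref{Rmk=Gap} describes the configuration that we cannot exclude.

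\medskip

The model for our argument is classical. A hyperbolic group acts on its boundary as a convergence group, so a measure that is invariant under an infinite subgroup lives on finitely many points. We express the convergence property as an operator identity, which makes sense for linear combinations of group elements and for quantum groups. It leads to the following statement, Theorem \ref{Thm=Atomic} below.

\medskip
\noindent\emph{Key result (tracial case).} There is an amenable von Neumann algebra $\cN\supseteq\cM$, built from the boundary, such that for every diffuse $\cD\subseteq\cM$ all $\cD$-central normal states on $\cN$ are supported by one finite projection.
\medskip

For free groups the identity is the Cotlar formula of Mei and Ricard \cite{MR}. Central states on boundary algebras were used to study maximal amenability by Boutonnet and Carderi \cite{BCa}, and our quantum boundary is that of Vaes and Vergnioux \cite{VV}; see also \cite{VVV}. The key result is close in spirit to the duplicity conjecture of Kuhn and Steger on boundary realizations of tempered representations \cite{HKS}, and to Bowen's results on equivalence relations \cite{Bowen}.

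\medskip
\noindent\emph{Structure.} Section \ref{Sect=Prelim} fixes notation. Section \ref{Sect=Conv} introduces convergence algebras and passes to the continuous core. Section \ref{Sect=Atomic} proves the key result. In Section \ref{Sect=QG} we construct convergence algebras for free quantum groups. Theorems A and B are proved in Sections \ref{Sect=QN} and \ref{Sect=PT}.

\section{Preliminaries}\label{Sect=Prelim}

\subsection{Free quantum groups}
The quantum group $U_N^+(F)$ is universal for an $N$-dimensional representation $u$ such that $u$ and $F\overline uF^{-1}$ are unitary. The further relation $u=F\overline uF^{-1}$ defines $O_N^+(F)$. We call $\bG$ \textbf{admissible} if it is a finite free product of quantum groups $U_N^+(F)$, and of quantum groups $O_N^+(F)$ with $F\overline F\in\mathbb R\,\mathrm{id}_N$, all with $N\geq3$. Lemma \ref{Lem=Embed} will reduce everything to this case.

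Let $\bG$ be admissible, with Haar state $\varphi$. Its representations are described in \cite{Ban96,Ban97,Wang95}. Take one letter $s=\bar s$ for each orthogonal factor and two letters $s\neq\bar s$ for each unitary factor. The irreducible representations $u^x$ are indexed by the words $x$ in these letters, $\bar x$ is obtained by reversing $x$ and conjugating its letters, and
\[
x\otimes y\simeq\bigoplus_{x=x'z,\ y=\bar zy'}x'y'.
\]
For $x=s_1\cdots s_n$ we put $|x|=n$ and realize $u^x$ on a subspace $H_x\subseteq H_{s_1}\otimes\dots\otimes H_{s_n}$, with projection $p_x$. A word of the form $s\bar ss\cdots$ is a \emph{block}. Then $p_x$ is the tensor product of the Jones--Wenzl projections of the maximal blocks of $x$. The quantum dimension $d_x$ is multiplicative over these blocks, and a block of length $k$ has dimension $[k+1]_{q_s}$, where $q_s+q_s^{-1}=d_s$ and $0<q_s<1$.

Let $Q_x$ be the Woronowicz matrix, so that $\Tr Q_x^{\pm1}=d_x$. Let $t_x\in H_x\otimes H_{\bar x}$ be an invariant unit vector. Its Schmidt coefficients are at most $(\max_\pm\|Q_x^{\pm1}\|/d_x)^{1/2}$.

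\begin{lem}\label{Lem=Rep}
There are constants $C$, $1<c_1\leq c_2$ and $\vartheta<1$ such that the following hold for all words.
\begin{enumerate}
\item $\max(d_x,d_y)\leq d_{xy}\leq d_xd_y\leq Cd_{xy}$ and $c_1^{|x|}\leq d_x\leq c_2^{|x|}$.
\item $\|Q_x^{\pm1}\|\leq\vartheta^{|x|}d_x$.
\item $\|(p_{xy}\otimes1)(1\otimes p_{yz})-p_{xyz}\|\leq C/d_y$.
\item For $x=x'z$ and $y=\bar zy'$, an isometric intertwiner $H_{x'y'}\to H_x\otimes H_y$ is given by
\[
V=\kappa\,(p_x\otimes p_y)(1\otimes t_z\otimes1)p_{x'y'},\qquad 1\leq\kappa\leq C.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from $q^{-k}\leq[k+1]_q\leq q^{-k}/(1-q^2)$, which also gives $d_x\geq\prod_iq_{s_i}^{-1}$. If $\lambda$ is an eigenvalue of $Q_s$, then Cauchy--Schwarz gives $(d_s-\lambda)(d_s-\lambda^{-1})\geq(N-1)^2>1$. Hence $q_s<\lambda<q_s^{-1}$, and (2) follows.

For a single block, (3) and (4) are in \cite[Appendix A]{VV}; see \cite{VVV} for unitary letters. Explicitly, with $a=|x'|$, $b=|y'|$, $c=|z|$,
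\[
\kappa^{-2}=\frac{[a+b+c+1]!\,[a]!\,[b]!\,[c]!}{[a+b+1]!\,[a+c]!\,[b+c]!\,[c+1]},
\]
which is bounded below because the powers of $q$ cancel. The general case reduces to this one. In (3) the left side vanishes unless $y$ is empty or a block, and then only the maximal block around $y$ contributes. In (4) only the first block of $z$ and its continuations in $x'$ and $y'$ contribute to $\kappa$.
\end{proof}

Let $\cA_x$ be the span of the coefficients $u^x_{\alpha,\beta}=(\alpha^*\otimes1)u^x(\beta\otimes1)$. By the orthogonality relations, $u^x_{\alpha,\beta}\mapsto d_x^{-1/2}\,\overline{Q_x^{-1/2}\alpha}\otimes\beta$ identifies $\cA_x\subseteq L_2(\bG)$ unitarily with $E_x=\overline{H_x}\otimes H_x$. Under this identification, the component $E_x\otimes E_y\to E_{x'y'}$ of the multiplication map is
\begin{equation}\label{Eqn=Product}
(d_xd_y/d_{x'y'})^{1/2}\ \overline{V^*}\otimes V^*.
\end{equation}
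The modular operator acts on $E_x$ by a tensor product of $Q_x$ and its conjugate.

\subsection{Von Neumann algebras and continuous cores}
Our reference is \cite{Takesaki}. Throughout, $\cM$ carries a normal faithful state $\varphi$ with cyclic vector $\Omega$, modular operator $\nabla$ and modular conjugation $J$. We put $\|x\|_\varphi=\|x\Omega\|$. Inner products are linear in the first variable. `Amenable' means injective, and `with expectation' refers to a normal faithful conditional expectation. A diffuse $\sigma$-finite algebra has a normal faithful state with diffuse centralizer \cite[Lemma 2.1]{HU}.

Let $\tM$ be the continuous core of $\cM$, with trace $\tau$. Each normal faithful state $\psi$ gives unitaries $\lambda_t^\psi\in\tM$ implementing $\sigma^\psi$. They generate an abelian algebra $\cL_\psi$ on which $\tau$ is semifinite. If $\cP\subseteq\cM$ is $\sigma^\psi$-invariant, then $c_\psi(\cP)=\cP\vee\cL_\psi$ is the core of $\cP$, and it is amenable if and only if $\cP$ is.

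A normal left $\tM$-module $\cK$ is a direct sum of modules $L_2(\tM)p_j$ with $\tau(p_j)<\infty$. Let $\eta_j\in\cK$ correspond to $p_j$. Then
\begin{equation}\label{Eqn=Trace}
\Tr(y)=\sum_j\langle y\eta_j,\eta_j\rangle,\qquad \Big\|\sum_jc_j\eta_j\Big\|^2\leq\sum_j\|c_j\|_2^2,
\end{equation}
where $\Tr$ is the canonical trace on the commutant of $\tM$ and $c_j\in\tM\cap L_2(\tM)$. If $\xi=p\xi$ for a projection $p\in\tM$, then the projection onto $\overline{\tM\xi}$ has trace at most $\tau(p)$. A vector $\zeta$ is \emph{bounded} if $\|c\zeta\|\leq C\|c\|_2$ for some $C$ and all $c$. Bounded vectors are dense in every submodule.

\section{Convergence algebras}\label{Sect=Conv}

\subsection{Definition and first example}
An operator $T$ on $L_2(\cM)$ has \emph{weight} $\mu>0$ if $\nabla^{it}T\nabla^{-it}=\mu^{it}T$. Let $\cA=\bigoplus_{n\geq0}\cA_n$ be a $\sigma$-weakly dense unital $*$-subalgebra of $\cM$. We assume that the $\cA_n$ are finite dimensional, self-adjoint, $\sigma^\varphi$-invariant and mutually orthogonal, and that the number of weights occurring in $\cA_n$ is polynomially bounded in $n$.

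An operator $T$ has \emph{finite propagation} if there is $r$ with $T\cA_n\Omega\subseteq\sum_{|m-n|\leq r}\cA_m\Omega$ for all $n$. If $T$ and $T^*$ have finite propagation, we define $T\lm b$ and $b\rmu T$ in $\cA$, for $b\in\cA$, by
\[
(T\lm b)\Omega=Tb\Omega,\qquad b\rmu T=(T^*\lm b^*)^*.
\]
For $T\in\cA$ these are the products $Tb$ and $bT$. If $T$ has weight $\mu$, then
\begin{equation}\label{Eqn=Right}
(b\rmu T)\Omega=\mu^{-1/2}JT^*Jb\Omega.
\end{equation}
Define operators on $L_2(\cM)$ by
\begin{align*}
D_S(b)&=Sb-S\lm b,\\
\sC_{S,T}(b)&=D_S(b)T-D_S(b\rmu T)=SbT-(S\lm b)T-S(b\rmu T)+S\lm(b\rmu T).
\end{align*}

\begin{dfn}\label{Dfn=Conv}
A \textbf{convergence algebra} for $(\cM,\varphi)$ is a $*$-algebra $\cA\subseteq\cB\subseteq B(L_2(\cM))$ with the following properties.
\begin{enumerate}
\item[(C1)] $\cB$ is spanned by operators that have a weight and finite propagation.
\item[(C2)] The norm closure of $\cB$ is nuclear.
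\item[(C3)] For all $S,T\in\cB$ there are $C$ and $\theta<1$ such that $\|\sC_{S,T}(b)\|\leq C\theta^n\|b\|_\varphi$ for all $n$ and all $b\in\cA_n$.
\end{enumerate}
\end{dfn}

We have $\sC_{S,T}=0$ for $S\in\cA$, and $\sC_{S,c}(b)=S\lm(bc)-(S\lm b)c$ for $c\in\cA$. A direct computation gives
\begin{equation}\label{Eqn=Leibniz}
\begin{split}
\sC_{S,T_1T_2}(b)&=\sC_{S,T_1}(b)T_2+\sC_{S,T_2}(b\rmu T_1),\\
\sC_{S_1S_2,T}(b)&=S_1\sC_{S_2,T}(b)+\sC_{S_1,T}(S_2\lm b)+D_{S_1}\big((S_2\lm b)\rmu T-S_2\lm(b\rmu T)\big).
\end{split}
\end{equation}

\begin{prop}\label{Prop=Hyp}
If $\Gamma$ is hyperbolic, then $L(\Gamma)$ has a convergence algebra.
\end{prop}
\begin{proof}
Let $\cA_n$ be the span of the $\lambda_g$ with $|g|=n$, and let $(g|h)$ be the Gromov product. Consider the functions $f\in\ell_\infty(\Gamma)$ with $|f(g)-f(h)|\leq Ce^{-\varepsilon(g|h)}$ for some $C,\varepsilon>0$. They form a left translation invariant dense $*$-subalgebra of $C(\Gamma\cup\partial\Gamma)$. Let $\cB$ be the span of the operators $\lambda_gf$. Then (C1) is clear, and (C2) follows from amenability of the action on $\Gamma\cup\partial\Gamma$ \cite[Section 5.3]{BO}. We have
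\begin{align*}
\sC_{f,f'}(\lambda_g)\delta_h&=(f(gh)-f(g))(f'(h)-f'(g^{-1}))\,\delta_{gh},\\
\sC_{f,\lambda_a}(\lambda_g)&=(f(ga)-f(g))\lambda_{ga}.
\end{align*}
Since $(gh|g)+(h|g^{-1})=|g|$, all these coefficients are $O(e^{-\varepsilon|g|})$, uniformly in $h$. For $b=\sum_gb_g\lambda_g\in\cA_n$ the two operators $\sC(b)$ therefore have norm at most $Ce^{-\varepsilon n}\|\sum_g|b_g|\lambda_g\|$. Rapid decay \cite{dlH} gives (C3) for these pairs. The general case follows from $\sC_{\lambda_af,T}=\lambda_a\sC_{f,T}$ and the first line of \eqref{Eqn=Leibniz}.
\end{proof}

\subsection{Passing to the core}
Fix a convergence algebra $\cB$. Write $\cL=\cL_\varphi$, and let $E_\cL$ be the trace preserving expectation onto $\cL$. The map $xg\mapsto x\Omega\otimes g$ identifies $L_2(\tM)$ with $L_2(\cM)\otimes L_2(\cL)$, and we let $T\in\cB$ act as $T\otimes1$. Write $\lambda_t^\varphi=h^{it}$ and view $g\in\cL$ as a function of $h$. Then $g$ acts as $g(\nabla\otimes h)$. Hence $gT=Tg_\mu$ when $T$ has weight $\mu$, where $g_\mu(h)=g(\mu h)$.

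It follows that $\tB=\spn\cB\cL$ is a $*$-algebra. Let $\cI$ be the span of the $xg$ with $x\in\cA$ and $g\in\cL$ having support of finite trace. This is a $\sigma$-weakly dense $*$-subalgebra of $\tM$. As a subspace of $L_2(\tM)$ it is invariant under $\tB$. So the formulas above define $S\lm b$, $b\rmu T$ and $\sC_{S,T}(b)$ for $S,T\in\tB$ and $b\in\cI$. Since $\tau$ is a trace,
\[
\|S\lm b\|_2\leq\|S\|\,\|b\|_2,\qquad \|b\rmu T\|_2=\|T^*\lm b^*\|_2\leq\|T\|\,\|b\|_2.
\]
A sequence $b_k\in\cI$ is called \textbf{null} if it is bounded in norm and $\|E_\cL(x^*b_k)\|_2\to0$ for all $x\in\cA$. Representations of $\tB$ are always assumed to be unital and contractive.

\begin{lem}\label{Lem=Cotlar}
Let $(b_k)$ be null and $S,T\in\tB$. Then $\sC_{S,T}(b_k)\to0$ strongly in every representation of $\tB$ that is normal on $\cL$.
\end{lem}
\begin{proof}
We have $\sC_{gS,Tg'}(b)=g\,\sC_{S,T}(b)g'$ for $g,g'\in\cL$. So we may assume that $S,T\in\cB$ have weights, that of $T$ being $\mu$. For $x\in\cA$ we have $S\lm(xg)=(S\lm x)g$ and $(xg)\rmu T=(x\rmu T)g_\mu$, whence $\sC_{S,T}(xg)=\sC_{S,T}(x)g_\mu$.

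Choose an orthonormal basis $(x_i)$ of $\cA$ such that each $x_i$ has a weight and lies in some $\cA_n$. An element $b\in\cI$ is a finite sum $\sum_ix_ig_i$, where $g_i=E_\cL(x_i^*b)$ and $\sum_i|g_i|^2\leq\|b\|^2$.

Consider the part $\sum'_i\sC_{S,T}(x_i)(g_i)_\mu$ of $\sC_{S,T}(b)$ in which $x_i\in\cA_n$ has a fixed weight. It maps distinct eigenspaces of $\nabla\otimes1$ into distinct eigenspaces. On the eigenspace of $\nu$ it is the decomposable operator $h\mapsto\sC_{S,T}(\sum'_ig_i(\mu\nu h)x_i)$. By (C3) its norm is at most $C\theta^n\|b\|$.

There are polynomially many weights for each $n$. So the terms with $n>n_0$ contribute an operator whose norm tends to $0$ as $n_0\to\infty$, uniformly in $k$. Each of the finitely many other terms tends to $0$ strongly, because $(b_k)$ is null.
\end{proof}

Call a representation of $\tB$ \emph{normal} if its restriction to $\spn\cA\cL$ extends to a normal representation of $\tM$. Let $\cN$ be the von Neumann algebra generated by $\tB$ in the direct sum of all cyclic normal representations. Every normal representation extends normally to $\cN$. The defining representation on $L_2(\tM)$ is normal, so $\tB$ and $\tM$ embed isometrically in $\cN$.

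The algebra $\cN$ is \emph{amenable}. Indeed, $\cB$ generates an amenable subalgebra by (C2), and $\cN$ is obtained from it by adjoining the abelian group of normalizing unitaries $\lambda_t^\varphi$; see \cite[Proposition 6.8]{Connes}.

\begin{lem}\label{Lem=Phi}
Let $\tQ\subseteq\tM$ be an amenable subalgebra on which $\tau$ is semifinite, with Jones projection $j$. There is a normal ucp map $\Phi:\cN\to\langle\tM,j\rangle$ that is the identity on $\tM$.
\end{lem}
\begin{proof}
By amenability there is a conditional expectation $\Phi:B(L_2(\tM))\to\langle\tM,j\rangle$. Let $\Phi=W^*\pi(\cdot)W$ be the minimal Stinespring dilation of its restriction to $\tB$. Then $\pi(c)W=Wc$ for $c\in\spn\cA\cL$. It suffices to show that $\pi$ is normal.

The vectors $\pi(T)W\xi$, with $\xi\in\cI$ and $T\in\cB$ of some weight $\mu$, are total. Since $\pi(g)\pi(T)W\xi=\pi(T)Wg_\mu\xi$, the representation $\pi$ is normal on $\cL$. Fix $T$ and $\xi$, and put $\eta=W\xi$ and $\omega(c)=\langle\pi(T^*cT)\eta,\eta\rangle$. For $c\in\cI$ we have $\|\pi(c)\eta\|\leq\|\xi\|_{\tM}\|c\|_2$. Expanding $\sC_{T^*,T}(c)$ therefore gives
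\[
|\omega(c)|\leq C\|c\|_2+|\langle\pi(\sC_{T^*,T}(c))\eta,\eta\rangle|.
\]
By Lemma \ref{Lem=Cotlar}, $\omega(c_k)\to0$ for every bounded sequence $c_k\in\cI$ with $\|c_k\|_2\to0$. So for each projection $g\in\cL$ of finite trace, $\omega(g\cdot g)$ is strongly continuous on the unit ball of $\spn\cA\cL$, and it extends to a normal functional on $\tM$. As $g\uparrow1$ these functionals converge to $\omega$ in norm. Thus $\pi$ has a total set of normal vectors.
\end{proof}

\begin{rmk}\label{Rmk=Tracial}
If $\varphi$ is a trace, this subsection and the next section also apply, with the same proofs, to $\tM=\cM$ and $\cL=\bC$.
\end{rmk}

\section{Invariant states are atomic}\label{Sect=Atomic}

Let $\cK$ be the standard Hilbert space of $\cN$, viewed as an $\cN$-bimodule. As a left $\tM$-module it gives the vectors $\eta_j$ and the trace $\Tr$ of \eqref{Eqn=Trace}. The commutant $\cN'$ consists of right multiplications and commutes with $\tM$. Restricting $\Tr$ to $\cN'$ thus gives a normal faithful tracial weight on $\cN$, again denoted by $\Tr$. It need not be semifinite. For a group one should think of it as counting boundary points. For $\xi\in\cK$ put
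\[
a(\xi)=\sup\{\langle y\xi,\xi\rangle : y\in\cN',\ y\geq0,\ \Tr(y)\leq1\},
\]
which plays the role of the largest atom of $\xi$.

Let $p\in\tM$ be a projection with $\tau(p)<\infty$. We say that a von Neumann subalgebra $\cD\subseteq p\tM p$ is \textbf{diffuse over $\cL$} if it contains unitaries $u_k$ with $\|E_\cL(x^*u_k)\|_2\to0$ for all $x\in\cA$. By Kaplansky's theorem we can then choose contractions $b_k\in\cI$ with $\|b_k-u_k\|_2\to0$. The sequence $(b_k)$ is null.

\begin{lem}\label{Lem=Key}
Let $\cD$ be diffuse over $\cL$. Let $\xi=p\xi p\in\cK$ satisfy $u\xi=\xi u$ for all $u\in\cD$, and let $q$ be the projection onto $\overline{\tM\xi}$. If $S_1,\dots,S_m\in\cN$ and $\sum_iS_i^*S_i\leq1$, then
\[
\sum_i\|(1-q)S_i\xi\|^2\leq4\tau(p)\,a(\xi).
\]
\end{lem}
\begin{proof}
We may assume that $a(\xi)<\infty$ and, by Kaplansky's theorem, that $S_i\in\tB$. Let $\zeta_i\in(1-q)\cK$ be bounded vectors with $\sum_i\|\zeta_i\|^2\leq1$. Taking limits along a free ultrafilter, define
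\[
\Lambda(\eta)=\lim_k\sum_i\langle D_{S_i}(b_k)\eta,\zeta_iu_k\rangle,\qquad\eta\in\cK.
\]
The vectors $\zeta_iu_k$ are bounded with a constant independent of $k$, so $\|(S_i\lm b_k)^*\zeta_iu_k\|$ stays bounded. Hence $\Lambda=\langle\,\cdot\,,\chi\rangle$ for some $\chi\in\cK$.

We first compute $\Lambda(\xi)$. We have $\langle(S_i\lm b_k)\xi,\zeta_iu_k\rangle=\langle(S_i\lm b_k)u_k^*\xi,\zeta_i\rangle=0$. Also $(b_k-u_k)\xi\to0$ and $u_k\xi=\xi u_k$. Therefore
\begin{equation}\label{Eqn=LambdaXi}
\langle\xi,\chi\rangle=\sum_i\langle S_i\xi,\zeta_i\rangle.
\end{equation}

Next we use the convergence property. By Lemma \ref{Lem=Cotlar}, for $T\in\tB$,
\[
\Lambda(T\eta)=\lim_k\sum_i\langle D_{S_i}(b_k\rmu T)\eta,\zeta_iu_k\rangle.
\]
Define a positive functional on $\tB$ by $\rho(T)=\lim_k\langle T\lm b_k^*,b_k^*\rangle$. Then $\rho(1)=\tau(p)$ and $\lim_k\|b_k\rmu T\|_2^2=\rho(TT^*)$. Take finitely many $T_j\in\tB$ and put $c_j=b_k\rmu T_j$. By \eqref{Eqn=Trace}, both
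\[
\sum_i\Big\|S_i\sum_jc_j\eta_j\Big\|^2\qquad\text{and}\qquad\sum_i\Big\|\sum_j(S_i\lm c_j)\eta_j\Big\|^2
\]
are at most $\sum_j\|c_j\|_2^2$. Hence
\begin{equation}\label{Eqn=HS}
\Big|\sum_j\langle\eta_j,T_j^*\chi\rangle\Big|\leq2\Big(\sum_j\rho(T_jT_j^*)\Big)^{1/2}.
\end{equation}

For $\varepsilon>0$ let $(H_\varepsilon,\xi_\varepsilon)$ be the GNS space of $\rho+\varepsilon\langle\,\cdot\,\chi,\chi\rangle$ on $\tB$. Then $A(T\xi_\varepsilon)=T\chi$ defines a bounded $\tB$-module map $A:H_\varepsilon\to\cK$, so $AA^*\in\cN'$. By \eqref{Eqn=HS} and density of $\tB\xi_\varepsilon$,
\[
\Tr(AA^*)=\sum_j\|A^*\eta_j\|^2\leq4.
\]
It follows that
\[
|\langle\xi,\chi\rangle|^2=|\langle A^*\xi,\xi_\varepsilon\rangle|^2\leq4a(\xi)\big(\tau(p)+\varepsilon\|\chi\|^2\big).
\]
Let $\varepsilon\to0$, use \eqref{Eqn=LambdaXi}, and take the supremum over the $\zeta_i$.
\end{proof}

\begin{thm}\label{Thm=Atomic}
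Let $\cD\subseteq p\tM p$ be diffuse over $\cL$. Among the projections of finite trace in $\cD'\cap p\cN p$ there is a largest one, $e$, and $\Tr(e)\leq5\tau(p)$. Every $\cD$-central normal positive functional on $p\cN p$ is supported by $e$.
\end{thm}
\begin{proof}
Let $f\in\cD'\cap p\cN p$ be a projection with $\Tr(f)<\infty$, and let $f'\in\cN'$ be right multiplication by $f$. Let $\xi$ be the vector in the positive cone representing $\Tr(f\cdot f)$. It satisfies the hypothesis of Lemma \ref{Lem=Key}. For positive $y\in\cN'$ we have
\[
\langle y\xi,\xi\rangle=\Tr(f'yf')=\sum_j\langle yf'\eta_j,f'\eta_j\rangle.
\]
Thus $a(\xi)\leq1$. Moreover $y\xi\mapsto(yf'\eta_j)_j$ extends to an $\cN'$-modular partial isometry. Its entries $S_j\in\cN$ satisfy $\sum_jS_j^*S_j\leq1$ and $S_j\xi=f'\eta_j$. Since $q\leq f'$ and $\Tr(q)\leq\tau(p)$, Lemma \ref{Lem=Key} yields
\[
\Tr(f)-\tau(p)\leq\Tr(f'-q)=\sum_j\|(1-q)S_j\xi\|^2\leq4\tau(p).
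\]
The projections $f$ are closed under finite suprema. So their supremum $e$ has trace at most $5\tau(p)$.

Now let $\omega$ be a $\cD$-central normal positive functional on $p\cN p$, and let $\xi$ be its vector in the positive cone. Let $z$ be the supremum of all projections of finite trace in $\cN$. It is central. The vector $\xi_0=(1-z)\xi$ is $\cD$-central and $a(\xi_0)=0$. By Lemma \ref{Lem=Key}, $\overline{\tM\xi_0}=\overline{\cN\xi_0}$. The projection onto this space lies in $\cN'(1-z)$ and has finite trace, so it is $0$.

Hence $\omega$ lives on $\cN z$, where $\Tr$ is semifinite. Its density is integrable and commutes with $\cD$. The spectral projections of the density for intervals $[\delta,\infty)$, $\delta>0$, have finite trace and are therefore dominated by $e$.
\end{proof}

\section{Free quantum groups admit a convergence algebra}\label{Sect=QG}

Let $\bG$ be admissible and put $\cA_n=\bigoplus_{|x|=n}\cA_x$. The weights in $\cA_n$ are products of $2n$ numbers from a fixed finite set, so there are polynomially many. An element $f=(f_x)\in\ell_\infty(\widehat\bG)=\prod_xB(H_x)$ acts on $L_2(\bG)=\bigoplus_x\overline{H_x}\otimes H_x$ on the second leg. For a word $w$ and $a\in B(H_w)$ define $f^a\in\ell_\infty(\widehat\bG)$ by
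\[
f^a_{wy}=p_{wy}(a\otimes1)p_{wy},\qquad f^a_x=0\ \text{ if $x$ does not begin with $w$}.
\]
Let $\cB$ be the $*$-algebra generated by $\cA$ and all the $f^a$. Since $\nabla^{it}f^a\nabla^{-it}=f^{a_t}$ with $a_t=Q_w^{it}aQ_w^{-it}$, condition (C1) holds.

\subsection{The Cotlar identity}
For $f=f^a$ define $\check f_x\in B(H_x)$ by $t_x^*(\check f_x\otimes1)=t_x^*(1\otimes f_{\bar x})$. The identity $\varphi((b\rmu f)c)=\varphi(b(f\lm c))$ and \eqref{Eqn=Product} show that $b\rmu f=\check f\lm b$. Sliding through the nested invariant vectors, we find that $\check f$ is the mirror image of a function of the same kind. Namely $\check f_{y\bar w}=p_{y\bar w}(1\otimes\check a)p_{y\bar w}$ for some $\check a\in B(H_{\bar w})$, and $\check f$ vanishes on all other words.

\begin{lem}\label{Lem=Slide}
Let $f=f^a$ and $g=f^{a'}$. There is $C$ such that, with the notation of Lemma \ref{Lem=Rep}(4),
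\begin{align}
\|f_{x'y'}V^*-V^*(f_x\otimes1)\|&\leq C/d_{x'},\label{Eqn=E1}\\
\|V^*(1\otimes g_y-\check g_x\otimes1)\|&\leq C/d_z,\label{Eqn=E2}\\
\|[f_x,\check g_x]\|&\leq C/d_x.\label{Eqn=E3}
\end{align}
\end{lem}
\begin{proof}
We view all operators on the full tensor product of the letter spaces. Let $a\in B(H_w)$ and $a'\in B(H_{w'})$. For a word $wv$ and any word $r$,
\[
(f_{wv}\otimes1)p_{wvr}=(p_{wv}\otimes1)(1\otimes p_{vr})(a\otimes1)p_{wvr}.
\]
By Lemma \ref{Lem=Rep}(3) this is within $C/d_v$ of $f_{wvr}$. After enlarging $C$ to cover short words, and applying the same argument to $f^*$, we get for all words $x,r$
\begin{equation}\label{Eqn=Local}
\|(f_x\otimes1)p_{xr}-f_{xr}\|\leq C/d_x,\qquad\|p_{xr}(f_x\otimes1)-f_{xr}\|\leq C/d_x.
\end{equation}
The mirror image of \eqref{Eqn=Local} holds for $\check g$.

Now write $V^*=\kappa\,p_{x'y'}(1\otimes t_z^*\otimes1)(p_x\otimes p_y)$. By \eqref{Eqn=Local}, both terms in \eqref{Eqn=E1} are within $C/d_{x'}$ of
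\[
\kappa\,p_{x'y'}(f_{x'}\otimes t_z^*\otimes1)(p_x\otimes p_y).
\]
Likewise, up to errors $C/d_z$, the two terms in \eqref{Eqn=E2} arise from $V^*$ on replacing $t_z^*$ by $t_z^*(1\otimes g_{\bar z})$ and by $t_z^*(\check g_z\otimes1)$. These two functionals are equal.

For \eqref{Eqn=E3} we may assume that $x=wv\bar w'$. In the product
\[
f_x\check g_x=p_x(a\otimes1)\,p_x\,(1\otimes\check a')p_x
\]
replace the middle projection by $(1\otimes p_{v\bar w'})(p_{wv}\otimes1)$, at the cost of an error $C/d_v$. These two projections are absorbed by the outer ones, leaving $p_x(a\otimes1\otimes\check a')p_x$. The same argument applies to $\check g_xf_x$.
\end{proof}

The next lemma is a Haagerup type inequality. It is where the assumption $N\geq3$ enters, through Lemma \ref{Lem=Rep}(2). We write $b_x$ for the component of $b$ in $\cA_x$.

\begin{lem}\label{Lem=Haagerup}
There are $C$ and $\theta<1$ with the following property. Fix $n$. For all $x=x'z$ and $y=\bar zy'$ with $|x|=n$, let $G:H_x\otimes H_y\to H_{x'y'}$ be an operator with $\|G\|\leq\gamma_x/\max(d_{x'},d_z)$. For $b\in\cA_n$ let $b_G$ be the operator obtained from left multiplication by $b$ on replacing $\overline{V^*}\otimes V^*$ in \eqref{Eqn=Product} by $\overline{V^*}\otimes G$. Then
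\[
\|b_G\|\leq C\theta^n\Big(\sum_x\gamma_x^2\|b_x\|_\varphi^2\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
The scalar in \eqref{Eqn=Product} is at most $Cd_z$. Let $c_y\in E_y$. Contracting a leg of $b_x$ with a leg of $c_y$ by means of $t_z$ is a product of two Hilbert--Schmidt matrices with a matrix in between, whose norm is the largest Schmidt coefficient of $t_z$. By Lemma \ref{Lem=Rep},
\[
\|(\overline{V^*}\otimes1)(b_x\otimes c_y)\|\leq C\vartheta^{|z|/2}\|b_x\|_\varphi\|c_y\|.
\]
So the contribution of $(x',z,y')$ has norm at most
\[
C\,\vartheta^{|z|/2}\min(1,d_z/d_{x'})\,\gamma_x\|b_x\|_\varphi\|c_y\|.
\]
Choose $\varepsilon>0$ with $c_2^\varepsilon<c_1^{1-\varepsilon}$. Distinguishing $|z|\geq\varepsilon n$ and $|z|<\varepsilon n$, we see that $\vartheta^{|z|/2}\min(1,d_z/d_{x'})\leq\theta_0^n$ for some $\theta_0<1$.

For fixed $|z|$, the word $x'y'$ determines $x'$ and $y'$. Apply Cauchy--Schwarz to the sum over $z$, and then sum the squares over $x'$ and $y'$. This gives the claimed bound with $\theta_0$, for each of the $n+1$ values of $|z|$. Any $\theta\in(\theta_0,1)$ now works.
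\end{proof}

\begin{prop}\label{Prop=C3}
The algebra $\cB$ satisfies {\rm(C3)}.
\end{prop}
\begin{proof}
Put $\|b\|_d^2=\sum_xd_x^2\|b_x\|_\varphi^2$. Lemma \ref{Lem=Haagerup} with $G=V^*$ and $\gamma_x=d_x$ gives
\begin{equation}\label{Eqn=RD}
\|b\|\leq C\theta^n\|b\|_d,\qquad b\in\cA_n.
\end{equation}
Call a linear map $\cA\to\cA$ \emph{negligible} if it has finite propagation and is bounded from $\|\cdot\|_\varphi$ to $\|\cdot\|_d$. The generators $f^a$ and $c\in\cA_1$ change a word by at most one letter, and $J$ maps $E_x$ onto $E_{\bar x}$. So all $S\in\cB$, and $J$, are bounded for both norms. By \eqref{Eqn=Right}, negligible maps remain negligible when composed on either side with $S\lm$ or $\rmu\, T$.

We claim that $b\mapsto(S\lm b)\rmu T-S\lm(b\rmu T)$ is negligible for all $S,T\in\cB$. By the Leibniz rule for commutators it is enough to consider generators.
\begin{itemize}
\item For $S,T\in\cA$ the map is zero.
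\item For $S=f^a$ and $T=f^{a'}$ use \eqref{Eqn=E3}.
\item For $S=f^a$ and $T\in\cA_1$ use \eqref{Eqn=E1}, with $|z|\leq1$.
\item For $S\in\cA_1$ and $T=f^{a'}$ conjugate the previous case by $J$.
\end{itemize}
This proves the claim. With \eqref{Eqn=RD} it gives (C3) whenever $T\in\cA$.

Next let $S=f=f^a$ and $T=g=f^{a'}$. Then $\sC_{f,g}(b)=b_G$, where
\[
G=\big(f_{x'y'}V^*-V^*(f_x\otimes1)\big)R,\qquad R=1\otimes g_y-\check g_x\otimes1.
\]
By \eqref{Eqn=E1}, $\|G\|\leq C/d_{x'}$. We also have
\[
G=f_{x'y'}V^*R-V^*R(f_x\otimes1)+V^*([f_x,\check g_x]\otimes1),
\]
so $\|G\|\leq C/d_z$ by \eqref{Eqn=E2} and \eqref{Eqn=E3}. Lemma \ref{Lem=Haagerup} gives (C3) for this pair.

Thus (C3) holds for generators. It extends to products by \eqref{Eqn=Leibniz}, first in $T$ and then in $S$. The last term in \eqref{Eqn=Leibniz} is controlled by the claim and \eqref{Eqn=RD}.
\end{proof}

\subsection{Nuclearity}
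We identify the closure of $\cB$ with a Toeplitz algebra and adapt the usual averaging proof of nuclearity for such algebras. For $\zeta\in E_x$ let $\ell(\zeta)$ map $\eta\in E_y$ to the projection of $\zeta\otimes\eta$ onto $E_{xy}\subseteq E_x\otimes E_y$. Let $\mathcal T$ be the unital C$^*$-algebra generated by the $\ell(\zeta)$ with $\zeta\in E_s$, $s$ a letter. It contains every $\ell(\zeta)$. It also contains the projection onto $\Omega$, and hence the compact operators.

\begin{prop}\label{Prop=C2}
The norm closure of $\cB$ equals $\mathcal T$, and $\mathcal T$ is nuclear.
\end{prop}
\begin{proof}
Let $\mathcal C$ be the closed linear span of the $f^a$. Each $f^a$ is a finite sum of operators $\ell(\zeta)\ell(\zeta')^*$, so $\mathcal C\subseteq\mathcal T$. For $a\in B(H_w)$, the element $f^a-\sum_sf^{p_{ws}(a\otimes1)p_{ws}}$ equals $a$ at $w$ and vanishes elsewhere. Hence $\mathcal C$ contains the finitely supported elements. It then contains every $f\in\ell_\infty(\widehat\bG)$ for which
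\begin{equation}\label{Eqn=Cont}
\sup_y\|f_{xy}-p_{xy}(f_x\otimes1)p_{xy}\|\to0\qquad\text{as }|x|\to\infty.
\end{equation}

Let $b=u^s_{\alpha,\beta}$, and let $b^+$ be the part of $b$ that raises the length. Then $b=b^++((b^*)^+)^*$. By \eqref{Eqn=Product}, with $(e_i)$ an orthonormal basis of $H_s$,
\[
b^+=\ell(b\Omega)\,g=\sum_iu^s_{\alpha,e_i}\,g^{(i)},
\]
where $g_y=(d_sd_y/d_{sy})^{1/2}$ and $g^{(i)}_y=(e_i^*\otimes1)p_{sy}(\beta\otimes1)$. The elements $g^{(i)}$ satisfy \eqref{Eqn=Cont} by Lemma \ref{Lem=Rep}(3). So do $g^{\pm1}$, since $g_y^2=[2][k+1]/[k+2]$, where $k+1$ is the length of the first maximal block of $sy$. The first expression for $b^+$ gives $\cB\subseteq\mathcal T$. Both together give $\ell(b\Omega)\in\overline\cB$.

Let $\iota_k:L_2(\bG)\to L_2(\bG)\otimes L_2(\bG)$ be the inclusion $E_{xy}\subseteq E_x\otimes E_y$ with $|x|=k$ on words of length at least $k$, and zero on shorter words. The $\iota_k$ have orthogonal ranges. Put $W_n=n^{-1/2}\sum_{k=1}^n\iota_k$. Then $r_n=(1-W_n^*W_n)^{1/2}$ acts on $E_x$ as the scalar $\max(1-|x|/n,0)^{1/2}$. Consider the ucp maps
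\[
\Psi_n(X)=W_n^*(X\otimes1)W_n+r_nXr_n,\qquad X\in B(L_2(\bG)).
\]
The map $\Psi_n$ factors through the compression to words of length at most $n$. It takes values in $\mathcal T$, because $W_n^*(\zeta\zeta'^*\otimes1)W_n=n^{-1}\ell(\zeta)\ell(\zeta')^*$ for homogeneous $\zeta,\zeta'$ with lengths in $[1,n]$.

For $\zeta\in E_s$ we have $\iota_k\ell(\zeta)^*=(\ell(\zeta)^*\otimes1)\iota_{k+1}$. By Lemma \ref{Lem=Rep}(3) we also have $\|\iota_{k+1}\ell(\zeta)-(\ell(\zeta)\otimes1)\iota_k\|\leq Cc_1^{-k}$. Hence $\|W_nT-(T\otimes1)W_n\|\to0$ and $\|[r_n,T]\|\to0$ for $T=\ell(\zeta)$ and $T=\ell(\zeta)^*$, and so for all $T\in\mathcal T$. Therefore $\Psi_n(T)\to T$ in norm.
\end{proof}

Thus $L_\infty(\bG)$ has a convergence algebra for every admissible $\bG$.

\subsection{The case of general $F$}

\begin{lem}\label{Lem=Embed}
For all $N\geq2$ and $F\in GL_N(\bC)$, the algebras $L_\infty(O_N^+(F))$ and $L_\infty(U_N^+(F))$ embed with expectation in $L_\infty(\bG)$ for some admissible $\bG$.
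\end{lem}
\begin{proof}
We construct state preserving embeddings with modular invariant range. Such embeddings pass to free products. By \cite{Wang02}, $O_N^+(F)$ is a free product of free unitary quantum groups and of quantum groups $O_{N'}^+(F')$ with $F'\overline{F'}$ scalar. So only factors of size $1$ or $2$ need attention. Those of size $1$ give $\bC^2$ or $L(\mathbb Z)$. Those of size $2$ give $L_\infty(SU_q(2))$, or a subalgebra of $L(\mathbb Z)*L_\infty(SU_q(2))$ with a state preserving expectation \cite{Ban96,Ban97}.

The algebras $\bC^2$, $L(\mathbb Z)$ and $L_\infty(SU_{\pm1}(2))$ are tracial and hyperfinite. They embed in $L_\infty(O_3^+)$, which is a II$_1$ factor \cite{VV}.

For $0<|q|<1$ we have $L_\infty(SU_q(2))=B(\ell_2)\,\overline\otimes\,L_\infty(\mathbb T)$, and the Haar state has density $\operatorname{diag}((1-q^2)q^{2k})\otimes1$. Take $\bG=U_3^+(F_0)*O_3^+$ with $F_0^*F_0=\operatorname{diag}(|q|,1,|q|^{-1})$. The subfactor $L_\infty(O_3^+)$ lies in the centralizer of $\varphi$ and has trivial relative commutant \cite{Ueda}. So the centralizer is a II$_1$ factor.

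Since $q^2$ is an eigenvalue of $\nabla$, polar decomposition and comparison of projections in the centralizer give an isometry $v$ that has a weight and satisfies $\varphi(vv^*)=q^2$. Put $e=1-vv^*$. The matrix units $v^iev^{*k}$, together with a diffuse abelian subalgebra of the corner of the centralizer by $e$, generate the required copy of $L_\infty(SU_q(2))$.
\end{proof}

\section{Quasi-normalizers}\label{Sect=QN}

Assume that $\cM$ has a convergence algebra. For a diffuse abelian $\cD\subseteq\cM$ with expectation, put
\[
e_\cD=\bigvee\{f\in\cD'\cap\cN: f\text{ a projection},\ \Tr(f)<\infty\},\qquad
\cE(\cD)=\{x\in\cM:xe_\cD=e_\cD x\}.
\]
We have $e_{u\cD u^*}=ue_\cD u^*$ for unitaries $u\in\cM$, and $e_\cD$ commutes with $\cD'\cap\tM$. Let $\psi$ be any normal faithful state whose centralizer contains $\cD$. Then $\cD'\cap\tM$ contains $\cL_\psi$. So $\cE(\cD)$ is $\sigma^\psi$-invariant, and thus with expectation.

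\begin{lem}\label{Lem=Ends}
Let $p\in\cL_\psi$ be a projection with $\tau(p)<\infty$. Then $\Tr(pe_\cD)\leq5\tau(p)$, and $pe_\cD$ supports every $\cD p$-central normal positive functional on $p\cN p$.
\end{lem}
\begin{proof}
Take unitaries $v_k\in\cD$ tending weakly to $0$. For $x,y\in\cA$ and $g\in\cL$ we have $E_\cL(x^*v_kyg)=\varphi(x^*v_ky)g$, and $\varphi(x^*v_ky)\to0$. Approximating $p$ in $\|\cdot\|_2$ by elements of $\cI$, we get $\|E_\cL(x^*v_kp)\|_2\to0$. So $\cD p$ is diffuse over $\cL$.

Let $e$ be the projection given by Theorem \ref{Thm=Atomic}. Clearly $e\leq pe_\cD$. If $f\in\cD'\cap\cN$ is a projection of finite trace, then the functional $\Tr(pfp\,\cdot\,)$ is $\cD p$-central, so $e$ dominates the range projection of $pf$. Hence $e=pe_\cD$.
\end{proof}

\begin{lem}\label{Lem=Amenable}
Let $\cP\subseteq\cM$ be $\sigma^\psi$-invariant. Let $e\leq e_\cD$ be a projection commuting with $\cP$ and $\cL_\psi$, such that $xe\neq0$ for all non-zero $x\in\tM$. Then $\cP$ is amenable.
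\end{lem}
\begin{proof}
Let $p\in\cL_\psi$ be a projection of finite trace. The algebra $pe\,\cN pe$ is amenable and has a finite trace, so all its von Neumann subalgebras are amenable. One of them is $pc_\psi(\cP)pe\simeq pc_\psi(\cP)p$. Letting $p\uparrow1$ shows that $c_\psi(\cP)$ is amenable.
\end{proof}

\begin{lem}\label{Lem=Average}
Let $\cD\subseteq\cQ\subseteq\cM$ and suppose that $\cD x\subseteq\sum_{i=1}^mx_i\cQ$. Let $j$ be a projection commuting with $\cQ$ in some von Neumann algebra containing $\cM$. Then there is $C$ such that the $\sigma$-weakly closed convex hull of
\[
\Big\{Cu^*\Big(\sum_ix_ijx_i^*\Big)u : u\in\cD\text{ unitary}\Big\}
\]
contains an element $d$ that commutes with $\cD$ and satisfies $d\geq xjx^*$.
\end{lem}
\begin{proof}
By the closed graph theorem there is $C$ such that for every unitary $u\in\cD$ we can write $ux=\sum_ix_iy_i$ with $y_i\in\cQ$ and $\sum_iy_i^*y_i\leq C$. Then $uxj=\sum_ix_ijy_i$, so $uxjx^*u^*\leq C\sum_ix_ijx_i^*$. Thus every element of the convex hull dominates $xjx^*$. By the Markov--Kakutani theorem it contains a point fixed by the unitary group of $\cD$.
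\end{proof}

\begin{proof}[Proof of Theorem A]
First assume that $\cM$ has a convergence algebra.

\smallskip
(1) Choose a normal faithful state $\psi$ that factors through an expectation onto $\cQ$, and whose centralizer contains a diffuse abelian $\cD\subseteq\cQ$. Put $\tQ=c_\psi(\cQ)$, and let $j$ and $\Phi$ be as in Lemma \ref{Lem=Phi}. The formula $\Theta(a)j=j\Phi(a)j$ defines a normal conditional expectation $\Theta:\cN\to\tQ$ that is faithful on $\tM$. Its support projection $s$ commutes with $\tQ$, and $xs\neq0$ for all non-zero $x\in\tM$. We claim that
\begin{equation}\label{Eqn=Claim}
(1-e_\cD)xs=0,\qquad x\in\qN_\cM(\cQ).
\end{equation}

Take $d\in\langle\tM,j\rangle$ as in Lemma \ref{Lem=Average}, and let $p\in\cL_\psi$ be a projection of finite trace. Let $\widehat\tau$ be the canonical trace of $\langle\tM,j\rangle$. By lower semicontinuity,
\[
\widehat\tau(pdp)\leq C\sum_i\tau(px_ix_i^*p)<\infty.
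\]
Since $\Phi$ is $\tM$-bimodular, $a\mapsto\widehat\tau(pdp\,\Phi(a))$ is a normal positive functional that is $\cD p$-central and supported by $p$. By Lemma \ref{Lem=Ends} it vanishes on $1-e_\cD$. As $pdp\geq pxjx^*p$, we get $\Phi(1-e_\cD)^{1/2}pxj=0$. Letting $p\uparrow1$ gives $\Theta(x^*(1-e_\cD)x)=0$, which is \eqref{Eqn=Claim}.

Let $e$ be the supremum of the range projections of the elements $xs$, for $x\in\qN_\cM(\cQ)$. Then $s\leq e\leq e_\cD$. Since $\qN_\cM(\cQ)$ is a $\sigma^\psi$-invariant $*$-algebra and $s$ commutes with $\cL_\psi$, the projection $e$ commutes with $\qN_\cM(\cQ)$ and with $\cL_\psi$. Lemma \ref{Lem=Amenable} shows that $\qN_\cM(\cQ)''$ is amenable.

\smallskip
(2) Applying the above with $\cQ=\cD$ gives $s\leq e_\cD$. So $\cE(\cD)$ is amenable by Lemma \ref{Lem=Amenable}.

Let $x\in\qN_\cM(\cD)$, and let $f\in\cD'\cap\cN$ be a projection of finite trace. Lemma \ref{Lem=Average} with $j=f$ gives $d\in\cD'\cap\cN$ of finite trace with $d\geq xfx^*$. Hence $(1-e_\cD)xf=0$, and so $(1-e_\cD)xe_\cD=0$. The same holds for $x^*$, so $x\in\cE(\cD)$.

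Now let $\cD_0\subseteq\cD$ be diffuse. Clearly $e_\cD\leq e_{\cD_0}$. Conversely, for each projection $p\in\cL_\psi$ of finite trace, $pe_{\cD_0}$ has finite trace by Lemma \ref{Lem=Ends}. It commutes with $\cD$, because $\cD$ commutes with $\cD_0$. Thus $e_{\cD_0}=e_\cD$. It follows that $e_{\cD_1}=e_{\cD_2}$ when $\cD_1\cap\cD_2$ is diffuse. In particular $ue_\cD u^*=e_\cD$ when $u\cD u^*\cap\cD$ is diffuse.

Finally suppose that $\cD_1$ and $\cD_2$ commute. The algebra $\cD_1'\cap\cM$ is with expectation. Restrict to it a normal faithful state that has $\cD_2$ in its centralizer, and compose with the expectation. The resulting state has both $\cD_1$ and $\cD_2$ in its centralizer. So $\cD_1\vee\cD_2$ is with expectation, and $e_{\cD_1}=e_{\cD_1\vee\cD_2}=e_{\cD_2}$.

\smallskip
By Propositions \ref{Prop=Hyp}, \ref{Prop=C3} and \ref{Prop=C2}, this proves the theorem for hyperbolic groups and for admissible $\bG$. Both statements pass to subalgebras $\cM_0\subseteq\cM$ with expectation. Indeed, choose $\psi$ to factor through $\cM_0$. Then $\qN_{\cM_0}(\cQ)''$ and $\cE(\cD)\cap\cM_0$ are $\sigma^\psi$-invariant subalgebras of amenable algebras, so they are amenable and with expectation. Lemma \ref{Lem=Embed} completes the proof.
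\end{proof}

\section{Towards the Peterson--Thom property}\label{Sect=PT}

Let $(\cM,\tau)$ be a II$_1$ factor with a convergence algebra for $\tau$. This covers the factors in Theorem B. We work with $\tM=\cM$ and $\cL=\bC$, as in Remark \ref{Rmk=Tracial}.

For any diffuse $\cQ\subseteq\cM$ let $e_\cQ$ be the projection of Theorem \ref{Thm=Atomic}. If $\cQ\subseteq\cP$, then $e_\cP\leq e_\cQ$. If $\cP$ is amenable, then Lemma \ref{Lem=Phi} gives a normal $\cP$-central state $\omega_\cP=\tau\circ\Theta$ on $\cN$ extending $\tau$. In particular $e_\cP\neq0$.

\begin{prop}\label{Prop=Two}
Let $\cQ\subseteq\cM$ be amenable with $\cQ'\cap\cM=\bC$, and put $e=e_\cQ$. Then $\cZ=\cQ'\cap e\cN e$ is isomorphic to $\bC$ or $\bC^2$.
\end{prop}
\begin{proof}
We view $\cZ\subseteq L_2(e\cN e,\Tr)\subseteq\cK$. For $a\in\cZ$ the functional $\Tr(a\,\cdot\,)$ on $\cM$ is normal and $\cQ$-central, so it is a multiple of $\tau$. Hence, for $a,a'\in\cZ$, $x\in\cM$ and $u\in\cQ$,
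\begin{equation}\label{Eqn=Scalar}
\|xa\|_2=\|x\|_2\|a\|_2,\qquad\langle xa,a'u\rangle=\tau(xu^*)\langle a,a'\rangle.
\end{equation}

Let $a_1,a_2\in\cZ$, and let $r\in\cZ$ be orthogonal to $e$, $a_1$ and $a_2$. Given $\varepsilon>0$, choose $S,T\in\cB$ with $\|S\|\leq\|a_1\|$ and $\|T\|\leq\|a_2\|$ such that
\[
\|S^*r-a_1^*r\|_2<\varepsilon,\qquad\|Te-a_2\|_2<\varepsilon.
\]
Take $u_k\in\cQ$ and $b_k\in\cA$ as in Section \ref{Sect=Atomic}. By Lemma \ref{Lem=Cotlar},
\begin{multline*}
\langle b_kTe,S^*ru_k\rangle-\langle Te,(S\lm b_k)^*ru_k\rangle\\
-\langle(b_k\rmu T)e,S^*ru_k\rangle+\langle(S\lm(b_k\rmu T))e,ru_k\rangle\longrightarrow0.
\end{multline*}
By \eqref{Eqn=Scalar}, replacing $Te$ by $a_2$ and $S^*r$ by $a_1^*r$ changes this expression by $O(\varepsilon)$, uniformly in $k$. After the replacement the first term tends to $\langle a_1a_2,r\rangle$. The other three are multiples of $\langle a_2,r\rangle$, $\langle a_1,r\rangle$ and $\langle e,r\rangle$, so they vanish. We conclude that
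\[
a_1a_2\in\spn\{e,a_1,a_2\}\qquad\text{for all }a_1,a_2\in\cZ.
\]
Taking $a_1=a_2$ self-adjoint shows that $\cZ$ does not contain three non-zero mutually orthogonal projections. Taking two Pauli matrices excludes $\cZ\simeq M_2(\bC)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
(1) Put $e=e_\cQ$. The left $\cM$-module $\cK e$ has dimension $\Tr(e)\leq5$. So it is isomorphic to $M_{1,5}(L_2(\cM))r$ for a projection $r\in M_5(\cM)$. The right action of $e\cN e$ on it defines an amenable subalgebra $\cR\subseteq rM_5(\cM)r$.

Let $\cP\supseteq\cQ$ be amenable. The support $s$ of $\omega_\cP$ commutes with $\cP$ and satisfies $s\leq e$. Let $\xi\in\cK e$ be the vector in the positive cone representing $\omega_\cP$. Then $x\mapsto x\xi$ is an $\cM$-modular isometry $L_2(\cM)\to\cK e$. It therefore has the form $x\mapsto xv$ with $v\in M_{1,5}(\cM)$ and $vv^*=1$. For $a\in\cP$ we have $a\xi=\xi\cdot as$. So $av=v\theta(a)$, where $\theta(a)\in\cR$ corresponds to $as$.

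(2) For a non-zero projection $f\in\cZ$ let $\cP_f=\{x\in\cM:xf=fx\}$. By \eqref{Eqn=Scalar}, $x\mapsto xf$ embeds $\cP_f$ in the finite amenable algebra $f\cN f$, so $\cP_f$ is amenable. If $\cP\supseteq\cQ$ is maximal amenable, then $f=e_\cP$ is a non-zero projection in $\cZ$ and $\cP\subseteq\cP_f$. Hence $\cP=\cP_f$. By Proposition \ref{Prop=Two} there are at most three such $f$.
\end{proof}

\begin{rmk}\label{Rmk=Gap}
The Peterson--Thom property for $\cM$ would follow if $e_\cP=e_\cQ$ held for all diffuse amenable $\cQ\subseteq\cP$. The proof of Theorem A gives this equality for abelian $\cP$, and it holds for irreducible $\cQ$ whenever $\cZ=\bC$.

For irreducible $\cQ$ only one case remains. There $\cZ\simeq\bC^2$, so that $\cQ$ fixes two `boundary points', and some amenable $\cP\supseteq\cQ$ fixes just one of them. This cannot happen for subgroups of a hyperbolic group, where an element fixing one end of the axis of a loxodromic element fixes the other as well. We have not been able to exclude it for von Neumann subalgebras.
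\end{rmk}

\end{document}
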